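\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\FC}{\mathcal F C_b^\infty}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Strong uniqueness for the stochastic quantization of the sine-Gordon model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Dirichlet operator of the massive sine-Gordon field in two dimensions, that is, the generator of its stochastic quantization with space-time white noise. We show that it is essentially self-adjoint on smooth cylinder functions, and more generally $L^p$-unique for every finite $p$. The result holds on the torus and on the whole plane, for all $\beta^2<4\pi$, all values of the coupling constant and all Gibbs states. Earlier results for this model required a finite volume and a regularized noise. The main difficulty is that the drift is a distribution whose derivative has no sign. We replace it by a globally Lipschitz vector field that agrees with it outside of a small set, and show that the measure of this set decays faster than the gradients of the resulting semigroup can grow.
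\end{abstract}

\section{Introduction}

We study the second order operator
\begin{equation}\label{formalL}
LF=\operatorname{Tr}(D^2F)+\big\la(\Delta-m^2)\phi-\beta z:\!\sin(\beta\phi)\!:\,,\,DF\big\ra ,
\end{equation}
where $F$ is a function of a distribution $\phi$ on $\R^2$, $D$ is the gradient in $L^2(\R^2)$, $m>0$ is a mass, $z$ is a coupling constant, and the colons denote Wick ordering. This operator is symmetric with respect to the sine-Gordon measures, which are formally given by
\[
\nu(d\phi)\propto\exp\Big(\int_{\R^2}\big(z:\!\cos(\beta\phi)\!:-\tfrac12|\nabla\phi|^2-\tfrac{m^2}2\phi^2\big)dx\Big)d\phi .
\]
It is explicit only on smooth cylinder functions. The strong uniqueness problem asks whether these form a core, so that \eqref{formalL} determines a single semigroup on $L^p(\nu)$. For $p=2$, this is essential self-adjointness.

The question comes from the stochastic quantization program of Parisi and Wu \cite{PW}, in which $\nu$ is the equilibrium of the equation
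\begin{equation}\label{SPDE}
\partial_t\phi=(\Delta-m^2)\phi-\beta z:\!\sin(\beta\phi)\!:+\sqrt2\,\xi ,
\end{equation}
with $\xi$ a space-time white noise. The theory of Dirichlet forms constructs such dynamics from the Friedrichs extension of $L$, see \cite{AR}, and one would like to know that no other extension is possible. The measures are by now well understood, see e.g.\ \cite{Fr,AHK,Ba,GM}, and equation \eqref{SPDE} has been solved pathwise on the torus in \cite{HS,CHS,ORSW,BC}. As pointed out in \cite{AKMR}, pathwise well-posedness does not by itself yield strong uniqueness.

For polynomial interactions, strong uniqueness is proved in \cite{LR} in finite volume, for a modified equation in which the drift is multiplied by $(1-\Delta)^{-\gamma}$ and the noise by $(1-\Delta)^{-\gamma/2}$, with $\gamma>0$. The original case $\gamma=0$ is harder. A restricted form of Markov uniqueness is obtained for it in \cite{RZZ}. The core property for the $\Phi^4_2$ model is established in \cite{DD} on the torus, and very recently by Nagoji \cite{Na} on the plane, in both cases by estimating the linearization of the singular dynamics. For the sine-Gordon model, the closest result is that of Albeverio, Kawabi, Mihalache and R\"ockner \cite{AKMR}, where an earlier $L^1$ result of Wu is also discussed. They prove $L^p$-uniqueness on the torus, for the modified equation, under the conditions
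\[
0<\gamma\le1,\qquad \beta^2<4\pi\gamma,\qquad 1\le p<\frac12\Big(1+\frac{4\pi\gamma}{\beta^2}\Big).
\]
This range becomes empty as $\gamma\to0$. To our knowledge, strong uniqueness for \eqref{formalL} was open for every $\beta\neq0$, in finite as well as in infinite volume.

We solve this problem for all $\beta^2<4\pi$ and all finite $p$, on the plane and on the torus. No smallness or sign condition is imposed on $z$, and $\nu$ may be any Gibbs state. The proof uses neither the solution theory of \eqref{SPDE} nor correlation inequalities.

Section \ref{secmain} contains the definitions and the statements. The theorems are proved in Section \ref{secproof}, and the lemmas used along the way in Section \ref{seclem}.

\section{Main result}\label{secmain}

\paragraph{Notation.} We fix $m>0$ and $\beta>0$, and set
\[
A=\Delta-m^2,\qquad \alpha=\frac{\beta^2}{4\pi}.
\]
We assume throughout that $\alpha<1$. The coupling may be any function $z\in L^\infty(\R^2;\mathbb C)$; the operator \eqref{formalL} corresponds to a real constant. The bracket $\la\cdot,\cdot\ra$ is the bilinear pairing of distributions and test functions, $B_r$ is the disc of radius $r$ centered at the origin, and $\|X\|_{p,\nu}$ is the norm of $X$ in $L^p(\nu)$. We fix an even function $\eta\in C_c^\infty(B_1)$ with $\eta\ge0$ and $\int\eta=1$, and write $\eta_r=r^{-2}\eta(\cdot/r)$. Unless otherwise indicated, constants depend only on $m$, $\beta$, $\|z\|_{L^\infty}$ and on the auxiliary functions and exponents that are fixed once and for all.

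\paragraph{Setting of the problem.} For a real $\phi\in\mathcal S'(\R^2)$ and $0<\eps\le1$, the regularized Wick exponential is
\[
\zeta_\eps=z\,c_\eps\,e^{i\beta\eta_\eps*\phi},\qquad c_\eps=\exp\Big(\frac{\beta^2}2\la\eta_\eps,(-A)^{-1}\eta_\eps\ra\Big).
\]
Given an open disc $\Lambda$, let $\psi$ be the centered Gaussian field with covariance $(m^2-\Delta_\Lambda)^{-1}$, extended by zero, where $\Delta_\Lambda$ is the Dirichlet Laplacian. Let $\mathcal H_\Lambda$ be the set of real $h\in\mathcal S'(\R^2)$ such that $Ah=0$ in $\Lambda$, and let $\mu_\Lambda^h$ be the law of $\psi+h$.

\begin{lemma}\label{chaos}
Let $h\in\mathcal H_\Lambda$ and $p<\infty$. If $g$ is bounded with compact support in $\Lambda$, then $\la\zeta_\eps,g\ra$ has a limit $\la\zeta,g\ra$ in $L^p(\mu^h_\Lambda)$ as $\eps\to0$. The map $g\mapsto\la\zeta,g\ra$ extends linearly to $L^\infty(\Lambda)$, and sends bounded a.e.\ convergent sequences to convergent sequences of $L^p(\mu_\Lambda^h)$. Moreover, $\int e^{|\la\zeta,g\ra|}d\mu_\Lambda^h$ is bounded in terms of $\|g\|_{L^\infty}$ and of the radius of $\Lambda$, uniformly in $h$. The same bound holds for $\zeta_\eps$ when $2\eps\le\operatorname{dist}(\operatorname{supp}g,\partial\Lambda)$.
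\end{lemma}

We can therefore define the probability measures
\[
\Pi_\Lambda^h\propto e^{V_\Lambda}\mu_\Lambda^h,\qquad V_\Lambda=\Re\la\zeta,1_\Lambda\ra .
\]
A probability measure $\nu$ on $\mathcal S'(\R^2)$ is called a \emph{Gibbs state} if, for every disc $\Lambda$, there is a probability measure $\pi_\Lambda$ on $\mathcal H_\Lambda$ such that
\begin{equation}\label{DLR}
\nu=\int\Pi_\Lambda^h\,\pi_\Lambda(dh).
\end{equation}
This condition follows from the usual Dobrushin--Lanford--Ruelle equations. We assume no moment bound and no translation invariance.

The space $\FC$ of smooth cylinder functions consists of the functions
\begin{equation}\label{cyl}
F(\phi)=f(\la\phi,k_1\ra,\dots,\la\phi,k_J\ra),\qquad k_j\in C_c^\infty(\R^2),
\end{equation}
where $f$ is bounded with bounded derivatives of all orders. We write $DF=\sum_j\partial_jf\,k_j$.

\begin{lemma}\label{gibbs}
(i) Gibbs states exist for every $z\in L^\infty(\R^2;\mathbb C)$.

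(ii) Let $\nu$ be a Gibbs state and $p<\infty$. For $g$ bounded with compact support, $\la\zeta_\eps,g\ra$ has a limit $\la\zeta,g\ra$ in $L^p(\nu)$. For real $k\in C_c^\infty(\R^2)$, the function
\[
b(k)=\la\phi,Ak\ra-\beta\Im\la\zeta,k\ra
\]
belongs to $L^p(\nu)$, and $\int\la DF,k\ra\,d\nu=-\int F\,b(k)\,d\nu$ for all $F\in\FC$.
\end{lemma}

The rigorous form of \eqref{formalL} is then
\[
LF=\sum_{i,j}\partial_i\partial_jf\,\la k_i,k_j\ra+\sum_j\partial_jf\;b(k_j),\qquad F\in\FC .
\]
By Lemma \ref{gibbs}, we have $\int G\,LF\,d\nu=-\int\la DF,DG\ra\,d\nu$. The closure of the gradient form is a Dirichlet form. Its semigroup is symmetric and Markovian, and thus acts as a strongly continuous contraction semigroup on $L^p(\nu)$ for $1\le p<\infty$. The corresponding generator $L_p$ extends $L$. See \cite{AR,Eb} for these standard facts.

\begin{theorem}\label{mainth}
Let $m>0$, $0<\beta^2<4\pi$ and $z\in L^\infty(\R^2;\mathbb C)$, and let $\nu$ be any Gibbs state. Then $\FC$ is a core of $L_p$ for every $1\le p<\infty$. Hence, exactly one strongly continuous semigroup on $L^p(\nu)$ has a generator that extends $L$. In particular, $L$ is essentially self-adjoint in $L^2(\nu)$.
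\end{theorem}

The following counterpart is the case $\gamma=0$ of the problem studied in \cite{AKMR}.

\begin{theorem}\label{torusth}
Let $\mu$ be the free field of mass $m>0$ on $(\R/2\pi\mathbb Z)^2$, let $0<\beta^2<4\pi$, let $z$ be bounded, and let $\nu\propto e^{\Re\la\zeta,1\ra}\mu$. Then the conclusions of Theorem \ref{mainth} hold, with the $k_j$ in \eqref{cyl} taken to be trigonometric polynomials.
\end{theorem}

Some comments are in order. Essential self-adjointness implies Markov uniqueness: there is only one Dirichlet form whose generator extends $L$, with no quasi-regularity assumption. The range of $\beta$ is the natural one for this question. Indeed, when $\beta^2\ge4\pi$, the variance of $\la\zeta_\eps,k\ra$ under the free field diverges as $\eps\to0$, and the above definition of $L$ breaks down. We make no claim in that regime, nor for $m=0$.

\paragraph{Strategy of proof.} As in \cite{LR}, we solve the Kolmogorov equation for an approximate drift, and bound the product of the error on the drift with the gradient of the solution. The new point is the choice of the approximation. Plain mollification is not suitable, since it produces a Lipschitz constant of order $\eps^{-\alpha}$, and therefore gradients of size $\exp(Ct\eps^{-\alpha})$.

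We use instead the identity $e^{i\beta g'}-e^{i\beta g}=e^{i\beta g}(e^{i\beta(g'-g)}-1)$. It shows that the drift is Lipschitz, from a Sobolev space to its dual, on the set where $\zeta_\eps$ has norm at most $M$ in a H\"older space of order $-a$, with $a$ slightly larger than $\alpha$. We discard the values of the drift outside of this set, and extend what remains by Kirszbraun's theorem. The gradients then grow like $e^{\lambda t}$ with $\lambda\sim M^{2/(2-a)}$, while the discarded set has a measure of order $\exp(-cM^{2/\alpha})$. The second effect dominates for a suitable $a$ precisely when $\alpha<1$. A polynomial weight takes care of the infinite volume.

Modifying a function on a small set to make it Lipschitz is a classical device, see \cite{AF}, and \cite{CDL} for a related argument in transport theory. The tail exponent $2/\alpha$ is known for imaginary multiplicative chaos, see \cite{JSW}. We need it uniformly in the boundary condition, and derive it with the martingale method of \cite{LRV}.

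\section{Proof of Theorem \ref{mainth}}\label{secproof}

There are four parts. We first collect probabilistic and deterministic estimates. We then construct the Lipschitz drift, and study the associated Kolmogorov equation. The last part contains the duality argument.

We fix exponents such that
\[
\alpha<a<s<1,\qquad s\ge\frac12,\qquad 1<\sigma<2-s,
\]
and we set
\[
\theta=\frac{s+\sigma}2<1,\qquad \kappa=\frac{2-a}{\alpha}>1.
\]
Two large parameters $\lambda\ge1$ and $\ell\ge2$ will appear. No constant depends on $\lambda$, $\ell$ or $\eps$.

\subsection{Preliminary results}

The Gibbs state enters the proof only through Lemma \ref{gibbs} and the next lemma, in which $\zeta_0=\zeta$.

\begin{lemma}\label{moments}
Let $p\ge2$, $0\le\eps\le1$ and $0<\tau\le1$, and let $g$ be bounded and supported in a disc of radius one. Then
\begin{equation}\label{E1}
\|\la\zeta_\eps,g\ra\|_{p,\nu}\le C\big(\tau^{-\alpha/2}\|g\|_{L^1}+\sqrt p\,\tau^{(1-\alpha)/2}\|g\|_{L^2}\big),
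\end{equation}
with $C$ independent of $p$, $\tau$ and the disc. If $g$ is also smooth, then
\begin{equation}\label{E2}
\|\la\phi,g\ra\|_{p,\nu}\le C_p\|g\|_{H^{-1}}.
\end{equation}
\end{lemma}

We work on the torus $\T=(\R/2\pi\ell\mathbb Z)^2$, identified with the square $(-\pi\ell,\pi\ell]^2$. Consider the weight
\[
w(x)=\Big(1+4\ell^2\sum_{j=1}^2\sin^2\frac{x_j}{2\ell}\Big)^{-3/2}.
\]
It is comparable to $(1+|x|)^{-3}$ on the square, and each of its derivatives is bounded by a constant times $w$. For $r\in\R$, we equip $H^r(\T)$ with the two Hilbert norms
\[
\|v\|_r=\|(\lambda-\Delta)^{r/2}v\|_{L^2(\T)},\qquad \|v\|_{r,w}=\|wv\|_r .
\]
The size of a bounded function $Z$ on $\T$ is measured by
\[
[Z]=\sup_{j\ge0}2^{-ja}\|\Phi_j*Z\|_{L^\infty},\qquad \Phi_j=\eta_{2^{-j}}*\eta_{2^{-j}} .
\]

\begin{lemma}\label{product}
For $v\in H^s(\T)$ and $Z\in L^\infty(\T)$, we have
\begin{equation}\label{prod}
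\|Zv\|_{-s}\le C\lambda^{a/2-s}[Z]\,\|v\|_s .
\end{equation}
For $v$ real and $0<\eps\le1$, we have
\begin{equation}\label{compo}
\|e^{i\beta v}-1\|_{s,w}+\|\eta_\eps*v\|_{s,w}\le C\|v\|_{s,w}.
\end{equation}
\end{lemma}

\begin{lemma}\label{linear}
There exist $\delta_0>0$ and $\lambda_0\ge1$ with the following property. Let $\lambda\ge\lambda_0$, and let $(\Gamma_t)_{t\ge0}$ be a continuous family of operators such that $\|\Gamma_tv\|_{-s,w}\le\delta_0\lambda^{1-s}\|v\|_{s,w}$. Then the solution of $\partial_tv_t=Av_t+\Gamma_tv_t$ with smooth initial value $v_0$ satisfies
\[
\|v_t\|_{s,w}\le C\,t^{-\theta}e^{\lambda t}\|v_0\|_{-\sigma,w},\qquad t>0.
\]
\end{lemma}

We will also use the following consequence of the Plancherel and Minkowski inequalities. If $p\ge2$ and $X$ is a random distribution on $\T$, then, since $\sigma>1$,
\begin{equation}\label{fourier}
\big\|\|X\|_{-\sigma}\big\|_{p,\nu}^2\le\frac1{(2\pi\ell)^2}\sum_{\xi\in\ell^{-1}\mathbb Z^2}\frac{\|\la X,e^{i\xi\cdot x}\ra\|_{p,\nu}^2}{(1+|\xi|^2)^{\sigma}}\le C\sup_\xi\|\la X,e^{i\xi\cdot x}\ra\|_{p,\nu}^2 .
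\end{equation}
Together with \eqref{E1}, this shows in particular that the product of $\zeta$ with a bounded function supported in the square defines a random element of $H^{-\sigma}(\T)$.

\subsection{The drift is Lipschitz on a large set}

We start with a tail estimate.

\begin{proposition}\label{tail}
There exist $c,M_0>0$ such that, for $M\ge M_0$ and $0<\eps\le1$,
\[
\nu\big([1_{B_\ell}\zeta_\eps]>M\big)\le\ell^2\exp(-cM^{2/\alpha}).
\]
\end{proposition}

\begin{proof}
Write $Z=1_{B_\ell}\zeta_\eps$. For $0<r\le1$, we apply \eqref{E1} with $g=1_{B_\ell}\eta_r(x-\cdot)$ and $\tau=r^2/p$, and find
\[
\|(\eta_r*Z)(x)\|_{p,\nu}\le Cp^{\alpha/2}r^{-\alpha}.
\]
The function $\eta_r*Z$ is supported in $B_{\ell+1}$, and H\"older's inequality gives $\|\eta_r*\eta_r*Z\|_{L^\infty}\le Cr^{-2/p}\|\eta_r*Z\|_{L^p}$. Bounding the supremum over $j$ by a sum, we obtain, for $p\ge3/(a-\alpha)$,
\[
\int[Z]^pd\nu\le\ell^2(Cp^{\alpha/2})^p\sum_{j\ge0}2^{j(2-(a-\alpha)p)}\le\ell^2(C_1p^{\alpha/2})^p .
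\]
The result follows from Markov's inequality with $p=(M/(eC_1))^{2/\alpha}$.
\end{proof}

For real $g\in H^s(\T)$, define
\[
Z_g=1_{B_\ell}\,z\,c_\eps e^{i\beta g},\qquad \mathcal N(g)=-\beta\Im Z_g .
\]
Given $\delta\in(0,1]$, to be fixed in the next subsection, consider the set
\[
\mathcal G=\big\{g\in H^s(\T;\R):\ [Z_g]\le\delta\lambda^{1-a/2}\big\}.
\]

\begin{proposition}\label{extension}
There exists a map $N:H^s(\T;\R)\to H^{-s}(\T;\R)$ such that $N=\mathcal N$ on $\mathcal G$ and, for all $g$ and $g'$,
\[
\|N(g)\|_{-s,w}\le C_2\lambda,\qquad \|N(g')-N(g)\|_{-s,w}\le C_2\,\delta\lambda^{1-s}\|g'-g\|_{s,w}.
\]
The constant $C_2$ does not depend on $\delta$.
\end{proposition}

\begin{proof}
If $\mathcal G$ is empty, take $N=0$. Otherwise, let $g,g'\in\mathcal G$. Since
\[
w(Z_{g'}-Z_g)=Z_g\;w\,(e^{i\beta(g'-g)}-1),
\]
Lemma \ref{product} shows that $\mathcal N$ satisfies the second estimate on $\mathcal G$. It also satisfies the first one there, by \eqref{prod} with $v=w$ and the bound $\|w\|_s\le C\lambda^{s/2}$.

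Kirszbraun's theorem \cite{Ki,Va} states that a Lipschitz map from any subset of a real Hilbert space to another real Hilbert space extends to the whole space with the same Lipschitz constant. We apply it to the restriction of $\mathcal N$ to $\mathcal G$, with the norms $\|\cdot\|_{s,w}$ and $\|\cdot\|_{-s,w}$. We then compose the extension with the nearest point projection on the closed ball of radius $C_2\lambda$, which is $1$-Lipschitz and does not change the values on $\mathcal G$.
\end{proof}

\subsection{The approximate Kolmogorov equation}

Fix $F$ of the form \eqref{cyl}, and take $\ell$ so large that the $k_j$ are supported in $B_\ell$. Let $\chi=\chi_0(\cdot/\ell)$, where $\chi_0\in C_c^\infty(B_3)$ is equal to one on $B_2$. We view $\chi\phi$ as a distribution on $\T$. Conversely, for $e\in C^\infty(\T)$, we view $\chi e$ as an element of $C_c^\infty(\R^2)$.

Let $E_n$ be the space of real trigonometric polynomials on $\T$ with frequencies $|\xi|\le n$, let $(e_i)$ be an $L^2$-orthonormal basis of $E_n$, and let $P_n$ be the $L^2$-orthogonal projection on $E_n$. For $\lambda$, $\ell$ and $\eps$ fixed, the operator $v\mapsto\eta_\eps*P_nv$ converges to $v\mapsto\eta_\eps*v$ in the operator norm of $H^s(\T)$, and $P_nk_j\to k_j$ in $C^\infty(\T)$. By \eqref{compo}, we thus have, for all sufficiently large $n$,
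\begin{equation}\label{largen}
\|\eta_\eps*P_nv\|_{s,w}\le C_3\|v\|_{s,w},\qquad \|w^{-1}P_nk_j\|_{L^2}\le C_F,
\end{equation}
where $C_F$ denotes a constant that may depend on $F$. We now fix $\delta\in(0,1]$ such that $C_2C_3\delta\le\delta_0$, and we assume that $\lambda\ge\lambda_0$.

The map $y\mapsto N(\eta_\eps*y)$ is bounded and Lipschitz on the finite dimensional space $E_n$. Mollifying it in the variable $y$, we obtain a smooth map $N_n:E_n\to H^{-s}(\T)$, with bounded derivatives of all orders, such that
\begin{equation}\label{Nn}
\|N_n(y)-N(\eta_\eps*y)\|_{-s,w}\le\frac1n,\qquad \|DN_n(y)P_nv\|_{-s,w}\le\delta_0\lambda^{1-s}\|v\|_{s,w}.
\end{equation}
Let $W$ be a Brownian motion in $E_n$ with covariance matrix $\la\chi e_i,\chi e_j\ra$, and consider
\[
dY_t=\big(AY_t+P_nN_n(Y_t)\big)dt+\sqrt2\,dW_t,\qquad Y_0=y\in E_n .
\]
We set $u(t,y)=\E f(\la Y_t,k_1\ra,\dots,\la Y_t,k_J\ra)$. The noise is additive and the drift has bounded derivatives. Therefore, $u$ is smooth in $y$, its derivatives in $y$ are bounded on bounded time intervals, $|u|\le\|f\|_{L^\infty}$, and
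\begin{equation}\label{kolmo}
\partial_tu=\sum_{i,j}\la\chi e_i,\chi e_j\ra\,\partial_i\partial_ju+\la Ay+N_n(y),Du\ra ,
\end{equation}
where $Du=\sum_i\partial_iu\,e_i$.

\begin{proposition}\label{gradient}
For $n$ as in \eqref{largen}, $t>0$, $y\in E_n$ and $v\in H^{-\sigma}(\T)$,
\[
|\la v,Du(t,y)\ra|\le C_F\,t^{-\theta}e^{\lambda t}\|v\|_{-\sigma,w}.
\]
\end{proposition}

\begin{proof}
By density, we can assume that $v$ is smooth. Let $v_t$ be the solution in Lemma \ref{linear} with $v_0=v$ and $\Gamma_t=DN_n(Y_t)P_n$; the hypothesis of that lemma is \eqref{Nn}. Since $P_n$ commutes with $A$, the function $P_nv_t$ is the derivative of $Y_t$ with respect to $y$ in the direction $P_nv$. Hence
\[
\la v,Du(t,y)\ra=\E\sum_j\partial_jf\;\la v_t,P_nk_j\ra .
\]
By \eqref{largen}, we have $|\la v_t,P_nk_j\ra|\le C_F\|wv_t\|_{L^2}\le C_F\|v_t\|_{s,w}$, and Lemma \ref{linear} concludes the proof.
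\end{proof}

Define now
\[
U_t(\phi)=u(t,P_n(\chi\phi)).
\]
This is a function of the variables $\la\phi,\chi e_i\ra$, so that $U_t\in\FC$. The second order part of $LU_t$ is the same as in \eqref{kolmo}, and therefore
\begin{equation}\label{residual}
LU_t-\partial_tU_t=\la R,Du(t,P_n(\chi\phi))\ra ,
\end{equation}
where the residual is the time-independent random distribution
\[
R=\chi A\phi-A(\chi\phi)-\beta\Im(\chi\zeta)-N_n(P_n(\chi\phi)).
\]

\begin{proposition}\label{error}
Let $2\le p<\infty$. There exist $C_p,c_p>0$ such that, for $\lambda$ sufficiently large,
\[
\limsup_{\eps\to0}\,\limsup_{n\to\infty}\,\big\|\|R\|_{-\sigma,w}\big\|_{p,\nu}\le C_p\Big(\frac1\ell+\lambda\,\ell^{1/p}e^{-c_p\lambda^\kappa}\Big).
\]
\end{proposition}

\begin{proof}
Let $g=\eta_\eps*(\chi\phi)$. Since $\chi=1$ on $B_{\ell+1}$, we have $Z_g=1_{B_\ell}\zeta_\eps$. Consequently $R=R_1+\dots+R_5$, with
\begin{align*}
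R_1&=\chi A\phi-A(\chi\phi),&R_2&=-\beta\Im\big((\chi-1_{B_\ell})\zeta\big),\\
R_3&=-\beta\Im\big(1_{B_\ell}(\zeta-\zeta_\eps)\big),&R_4&=\mathcal N(g)-N(g),\\
R_5&=N(g)-N_n(P_n(\chi\phi)).&&
\end{align*}
We fix a smooth partition of unity $(\vartheta_j)_{j\in\mathbb Z^2}$ of the plane, made of the translates of a function supported in $B_1$.

\medskip\noindent\textbf{Step 1: the terms far from the origin.} For $k$ smooth, we have $\la R_1,k\ra=\la\phi,2\nabla\chi\cdot\nabla k+k\Delta\chi\ra$. When $k=we^{i\xi\cdot x}$, the test function on the right is supported in $\{2\ell\le|x|\le3\ell\}$. Its product with each $\vartheta_j$ has an $H^{-1}$ norm bounded by $C\ell^{-3}$, uniformly in $\xi$, because it involves only one derivative of $e^{i\xi\cdot x}$. At most $C\ell^2$ indices $j$ contribute. It follows from \eqref{E2} and \eqref{fourier} that $\big\|\|R_1\|_{-\sigma,w}\big\|_{p,\nu}\le C_p/\ell$. The term $R_2$ is supported in $\{\ell\le|x|\le3\ell\}$, and satisfies the same bound by \eqref{E1} with $\tau=1$.

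\medskip\noindent\textbf{Step 2: the regularization errors.} Since $\sum_j\|\vartheta_jw\|_{L^\infty}\le C$, where the sum is over the $\vartheta_j$ whose support meets $B_\ell$, estimate \eqref{E1} yields
\begin{equation}\label{unif}
\|\la\zeta_\eps,1_{B_\ell}we^{i\xi\cdot x}\ra\|_{p,\nu}\le C_p,\qquad 0\le\eps\le1,
\end{equation}
uniformly in $\xi$. Each Fourier coefficient of $wR_3$ tends to zero in $L^p(\nu)$ as $\eps\to0$ by Lemma \ref{gibbs}. Dominated convergence in the series \eqref{fourier} then shows that the contribution of $R_3$ vanishes in the limit.

Besides, $\eta_\eps*P_n(\chi\phi)\to g$ in $H^s(\T)$ for every $\phi$ as $n\to\infty$. Since $N$ is bounded and continuous, \eqref{Nn} shows that the contribution of $R_5$ vanishes in that limit.

\medskip\noindent\textbf{Step 3: the discarded set.} We have $R_4=0$ when $g\in\mathcal G$. By Proposition \ref{tail} with $M=\delta\lambda^{1-a/2}$, for $\lambda$ large,
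\[
\nu(g\notin\mathcal G)\le\ell^2e^{-c'\lambda^\kappa}.
\]
Moreover, $\big\|\|R_4\|_{-\sigma,w}\big\|_{2p,\nu}\le C_p\lambda$, by \eqref{fourier}, \eqref{unif} and Proposition \ref{extension}. H\"older's inequality gives
\[
\big\|\|R_4\|_{-\sigma,w}\big\|_{p,\nu}\le C_p\lambda\,\ell^{1/p}e^{-c'\lambda^\kappa/(2p)},
\]
uniformly in $\eps$ and $n$. This proves the proposition.
\end{proof}

\subsection{Conclusion and proof of the main theorems}

\paragraph{Proof of Theorem \ref{mainth}.} Since $1-L_p$ has a bounded inverse, $\FC$ is a core of $L_p$ as soon as $(1-L)\FC$ is dense in $L^p(\nu)$. It is enough to prove this density for $p\ge2$. Let $q$ be the conjugate exponent, and let $\varrho\in L^q(\nu)$ satisfy
\[
\int\varrho\,LG\,d\nu=\int\varrho\,G\,d\nu,\qquad\forall G\in\FC .
\]
We have to show that $\varrho=0$.

Fix $F\in\FC$ and $T>0$, and let $U_t$ be as above. By \eqref{kolmo}, $\partial_tu$ grows at most linearly in $y$, so that \eqref{E2} allows us to differentiate under the integral sign. Taking $G=U_t$ and using \eqref{residual}, we find
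\[
\frac d{dt}\Big(e^{-t}\int\varrho\,U_t\,d\nu\Big)=e^{-t}\int\varrho\,(\partial_tU_t-LU_t)\,d\nu=-e^{-t}\int\varrho\,\la R,Du\ra\,d\nu .
\]
We integrate over $[0,T]$ and apply Proposition \ref{gradient}. Since $\theta<1$, this gives
\[
\Big|\int\varrho\,U_0\,d\nu\Big|\le e^{-T}\|f\|_{L^\infty}\|\varrho\|_{1,\nu}+C_{F,T}\,\|\varrho\|_{q,\nu}\,e^{\lambda T}\big\|\|R\|_{-\sigma,w}\big\|_{p,\nu}.
\]
As $n\to\infty$, $U_0$ converges boundedly and pointwise to $F$. Letting $n\to\infty$ and then $\eps\to0$, we deduce from Proposition \ref{error} that
\[
\Big|\int\varrho\,F\,d\nu\Big|\le e^{-T}\|f\|_{L^\infty}\|\varrho\|_{1,\nu}+C_{F,T,p}\,\|\varrho\|_{q,\nu}\,e^{\lambda T}\Big(\frac1\ell+\lambda\,\ell^{1/p}e^{-c_p\lambda^\kappa}\Big).
\]
We choose $\ell=e^{2\lambda T}$ and let $\lambda\to\infty$. The last term tends to zero because $\kappa>1$. Letting finally $T\to\infty$, we obtain $\int\varrho F\,d\nu=0$. As $\FC$ is dense in $L^p(\nu)$, it follows that $\varrho=0$.

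If the generator of a strongly continuous semigroup on $L^p(\nu)$ extends $L$, then it is closed and thus extends $L_p$. The resolvent sets of the two generators intersect, so they coincide. For $p=2$, the closure of $L$ is the self-adjoint operator $L_2$. \qed

\paragraph{Proof of Theorem \ref{torusth}.} The argument of Section \ref{proofchaos} applies with $h=0$ and with the periodic heat kernel, which is bounded by $(4\pi t)^{-1}+C$. There is no boundary, and the function $\Theta_t$ used there reduces to $(t\wedge1)^{-\alpha/2}$. This gives \eqref{E1} and Lemma \ref{gibbs} (ii), as well as an $L^2$ bound on $d\nu/d\mu$. We then repeat the above proof on the fixed torus, taking $\ell=1$ and replacing $w$, $\chi$ and $1_{B_\ell}$ by the constant function one. The $U_t$ are cylinder functions based on trigonometric polynomials, and $R_1=R_2=0$. The last term in the final estimate becomes $C\lambda e^{\lambda T-c_p\lambda^\kappa}$, and it tends to zero as before. \qed

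\section{Proofs of the lemmas}\label{seclem}

\subsection{Proof of Lemma \ref{chaos}}\label{proofchaos}

\noindent\textbf{Step 1: a martingale.} Let $p_t$ and $p_t^\Lambda$ be the kernels of $e^{t\Delta}$ and $e^{t\Delta_\Lambda}$, and let $d(x)$ be the distance from $x$ to $\partial\Lambda$. With $\mathcal W$ a cylindrical Wiener process on $L^2(\Lambda)$, we realize $\psi$ as $\psi_0$, where
\[
\psi_t=\int_t^\infty e^{r(\Delta_\Lambda-m^2)/2}d\mathcal W_r .
\]
For $t>0$, the field $\psi_t$ is continuous in $\Lambda$. The distribution $h$ is smooth in $\Lambda$.

Let $g$ be bounded with compact support in $\Lambda$, and assume that $2\eps\le d$ on this support. The conditional expectation of $\la\zeta_\eps,g\ra$, given the increments of $\mathcal W$ after time $t$, is
\[
M_t^\eps=\int g\,z\,\omega_t^\eps\,e^{i\beta\eta_\eps*(\psi_t+h)}dx,
\]
where
\[
\log\omega^\eps_t(x)=\frac{\beta^2}2\int_0^\infty e^{-m^2r}\iint\eta_\eps(x-y)\eta_\eps(x-y')\big(p_r-1_{r<t}\,p_r^\Lambda\big)(y,y')\,dy\,dy'\,dr .
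\]
The strong Markov property of Brownian motion gives $0\le(p_r-p_r^\Lambda)(y,y')\le C/d(y)^2$. We use this bound for $r<\min(d(x)^2,t,1)$, and the bound $p_r\le(4\pi r)^{-1}$ for larger $r$. Since $\beta^2/(8\pi)=\alpha/2$, we obtain
\begin{equation}\label{omega}
\omega_t^\eps(x)\le C\,\Theta_t(x),\qquad \Theta_t(x):=d(x)^{-\alpha}+(t\wedge1)^{-\alpha/2}.
\end{equation}

As $t$ decreases from $\infty$ to $0$, $M^\eps_t$ is a continuous martingale. Convolution by $\eta_\eps$ is a contraction of $L^2$ that commutes with $e^{t\Delta}$, and $p_t^\Lambda\le p_t$. By It\^o's formula, the quadratic variations of the real and imaginary parts of $M^\eps$ therefore have densities bounded by $CQ_t(g)$, where
\[
Q_t(g)=e^{-m^2t}\big\la|g|\Theta_t,\,e^{t\Delta}(|g|\Theta_t)\big\ra .
\]
This bound is deterministic and does not depend on $h$. As a consequence, for $0<\tau\le\infty$, the variable $M_0^\eps-M_\tau^\eps$ is sub-Gaussian with variance parameter $C\int_0^\tau Q_t(g)dt$. In particular,
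\begin{equation}\label{subG}
\big(\E|M_0^\eps-M_\tau^\eps|^p\big)^{1/p}\le C\sqrt p\,\Big(\int_0^\tau Q_t(g)\,dt\Big)^{1/2},\qquad p\ge2.
\end{equation}

\medskip\noindent\textbf{Step 2: passing to the limit.} For $t\le1$, the mass of the layer $\{y\in\Lambda:d(y)<\rho\}$ under $p_t(x,\cdot)$ is at most $C_\Lambda\rho/\sqrt t$. Summing over dyadic layers and using $\alpha<1$, we find, for all $t>0$,
\[
\|\Theta_t\|_{L^1(\Lambda)}+\|e^{t\Delta}(1_\Lambda\Theta_t)\|_{L^\infty}\le C_\Lambda(t\wedge1)^{-\alpha/2},
\]
with $C_\Lambda$ depending only on the radius. Thus
\begin{equation}\label{Qbound}
Q_t(g)\le C_\Lambda\|g\|^2_{L^\infty}e^{-m^2t}(t\wedge1)^{-\alpha},
\end{equation}
which is integrable on $(0,\infty)$.

For $\tau>0$ fixed, $M_\tau^\eps$ converges boundedly and almost surely as $\eps\to0$. Together with \eqref{subG} for small $\tau$, this shows that $M_0^\eps=\la\zeta_\eps,g\ra$ is a Cauchy family in $L^p$. The mean $M^\eps_\infty$ is bounded by $C\int|g|\Theta_1$. The limit $\la\zeta,g\ra$ inherits this bound on its mean, as well as the sub-Gaussian bound with parameter $C\int_0^\infty Q_t(g)dt$. Both quantities tend to zero when $g\to0$ boundedly and a.e.\ in $\Lambda$, by dominated convergence. This yields the extension to $L^\infty(\Lambda)$ and its continuity. The exponential bounds follow from \eqref{Qbound}. \qed

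\subsection{Proof of Lemmas \ref{moments} and \ref{gibbs}}

\noindent\textbf{Step 1: from $\mu_\Lambda^h$ to $\nu$.} By Lemma \ref{chaos}, the density of $\Pi_\Lambda^h$ with respect to $\mu_\Lambda^h$ is bounded in $L^2(\mu_\Lambda^h)$, uniformly in $h$ and in the center of $\Lambda$. By \eqref{DLR} and the Cauchy--Schwarz inequality, for any random variable $X$,
\begin{equation}\label{transfer}
\int|X|^pd\nu\le C_\Lambda\int\|X\|^p_{L^{2p}(\mu_\Lambda^h)}\,\pi_\Lambda(dh).
\end{equation}
Take $X=\la\zeta_\eps-\zeta_{\eps'},g\ra$ and a disc that contains the support of $g$. Lemma \ref{chaos} and dominated convergence in $h$ show that $\la\zeta_\eps,g\ra$ converges in $L^p(\nu)$. The limit agrees with the one of Lemma \ref{chaos} for $\pi_\Lambda$-almost every $h$.

\medskip\noindent\textbf{Step 2: proof of \eqref{E1}.} Let $g$ be supported in a disc of radius one, and let $\Lambda$ be the concentric disc of radius three. For $t\le1$, we have $\Theta_t\le2t^{-\alpha/2}$ on the support of $g$. Hence
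\[
|M_\tau^\eps|\le C\tau^{-\alpha/2}\|g\|_{L^1},\qquad \int_0^\tau Q_t(g)\,dt\le C\tau^{1-\alpha}\|g\|_{L^2}^2 .
\]
Estimate \eqref{E1} follows from \eqref{subG} and \eqref{transfer} for $\eps>0$, and then for $\eps=0$ by Step 1.

\medskip\noindent\textbf{Step 3: proof of \eqref{E2}.} Let $k$ be real, smooth and supported in a disc of radius one, and choose $\Lambda$ as in Step 2. Under $\mu_\Lambda^h$, the variable $\la\phi,Ak\ra=\la\psi,Ak\ra$ is centered Gaussian with variance $\la k,-Ak\ra$. By \eqref{transfer}, we find $\|\la\phi,Ak\ra\|_{p,\nu}\le C_p\|k\|_{H^1}$.

Given $g$ as in \eqref{E2}, we write $g=\sum_jA(\vartheta_jA^{-1}g)$, with convergence in $\mathcal S(\R^2)$. The operator $A^{-1}$ is bounded from $H^{-1}$ to $H^1$, and its kernel is smooth and exponentially decaying away from the diagonal. Thus $\sum_j\|\vartheta_jA^{-1}g\|_{H^1}\le C\|g\|_{H^{-1}}$, and \eqref{E2} follows. This proves Lemma \ref{moments}, and also that $b(k)\in L^p(\nu)$.

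\medskip\noindent\textbf{Step 4: integration by parts.} Let $k\in C_c^\infty(\Lambda)$ be real. It follows from the definition of $\zeta$ that
\[
V_\Lambda(\phi+tk)=V_\Lambda(\phi)+\Re\la\zeta,e^{i\beta tk}-1\ra ,\qquad \mu_\Lambda^h\text{-a.s.}
\]
The Cameron--Martin formula gives
\[
\int(Fe^{V_\Lambda})(\phi+tk)\,d\mu_\Lambda^h=\int Fe^{V_\Lambda}\exp\Big(-t\la\phi,Ak\ra+\frac{t^2}2\la k,Ak\ra\Big)d\mu_\Lambda^h .
\]
The bounds of Lemma \ref{chaos} allow us to differentiate at $t=0$, and we obtain $\int\la DF,k\ra\,d\Pi_\Lambda^h=-\int F\,b(k)\,d\Pi_\Lambda^h$. Integration in $h$ completes the proof of Lemma \ref{gibbs} (ii).

\medskip\noindent\textbf{Step 5: existence.} Let $\mu$ be the free field on $\R^2$, and let $\nu_n\propto e^{\Re\la\zeta,1_{B_n}\ra}\mu$. By the Markov property, under $\mu$ and for any disc $\Lambda$, we have $\phi=\psi+h$ with $h\in\mathcal H_\Lambda$ independent of $\psi$. By Lemma \ref{chaos}, $\nu_n$ is therefore well defined. The part of the interaction located outside of $\Lambda$ is a function of $h$, so that $\nu_n$ is a Gibbs state for the coupling $z1_{B_n}$.

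Estimate \eqref{E2} holds uniformly in $n$, and shows that $(\nu_n)$ is tight in a weighted Sobolev space of negative order. Let $\nu$ be the weak limit of a subsequence, and fix $\Lambda$. For $n$ large, we have $\nu_n=\int\Pi_\Lambda^h\,\pi_n(dh)$. The laws of $\psi$ under the $\Pi_\Lambda^h$ are tight by Step 1, so that the laws $\pi_n$ of $h=\phi-\psi$ are tight as well.

Finally, the map $h\mapsto\Pi_\Lambda^h$ is weakly continuous. Indeed, convergence in $\mathcal H_\Lambda$ implies pointwise convergence in $\Lambda$, and $V_\Lambda(\psi+h)=\Re\la\zeta(\psi),1_\Lambda e^{i\beta h}\ra$, so that Lemma \ref{chaos} applies. Passing to the limit along a further subsequence gives \eqref{DLR}. The same argument shows that every limit point of $(\nu_n)$ is a Gibbs state. \qed

\subsection{Proof of Lemma \ref{product}}

Write $\mathsf d_yv=v(\cdot+y)-v$. For $G\in L^1(\T)$, we have the telescoping identity
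\[
\la Z,G\ra=\la\Phi_0*Z,\Phi_0*G\ra+\sum_{j\ge0}\big\la(\Phi_{j+1}+\Phi_j)*Z,\,(\Phi_{j+1}-\Phi_j)*G\big\ra .
\]
Since $\Phi_{j+1}-\Phi_j$ has zero mean and is supported in $B_{2^{1-j}}$, it follows that
\[
|\la Z,G\ra|\le C[Z]\Big(\|G\|_{L^1}+\sum_{j\ge0}2^{ja}\sup_{|y|\le2^{1-j}}\|\mathsf d_yG\|_{L^1}\Big).
\]
We take $G=vk$ with $k\in H^s(\T)$. By Plancherel's identity,
\[
\|v\|_{L^2}\le\lambda^{-s/2}\|v\|_s,\qquad \|\mathsf d_yv\|_{L^2}\le2\min(\lambda^{-s/2},|y|^s)\|v\|_s,
\]
and the same holds for $k$. Therefore
\[
\|\mathsf d_yG\|_{L^1}\le C\lambda^{-s}\min\big(1,(\sqrt\lambda\,|y|)^s\big)\|v\|_s\|k\|_s .
\]
As $0<a<s$, the sum over $j$ is bounded by $C\lambda^{a/2-s}\|v\|_s\|k\|_s$, and so is $\|G\|_{L^1}$. This gives \eqref{prod} by duality.

Using Plancherel's identity again, we have, uniformly in $\lambda$ and $\ell$,
\begin{equation}\label{gag}
\|v\|_s^2\asymp\lambda^s\|v\|_{L^2}^2+\int_{|y|\le1}\|\mathsf d_yv\|_{L^2}^2\frac{dy}{|y|^{2+2s}} .
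\end{equation}
For $|y|\le1$, we have $|\mathsf d_yw|\le C|y|\,w(\cdot+y)$ and $\mathsf d_y(wv)=w\,\mathsf d_yv+v(\cdot+y)\,\mathsf d_yw$. Hence
\[
\|v\|_{s,w}^2\asymp\lambda^s\|wv\|_{L^2}^2+\int_{|y|\le1}\|w\,\mathsf d_yv\|_{L^2}^2\frac{dy}{|y|^{2+2s}} .
\]
The right-hand side is multiplied at most by a constant when $v$ is composed with a Lipschitz function that vanishes at zero, or translated by a vector of length at most one. This proves \eqref{compo}. \qed

\subsection{Proof of Lemma \ref{linear}}

Since $s<1$, the Duhamel formula defines a unique solution in $C([0,\infty);H^s(\T))$. The function $\tilde v_t=e^{-\lambda t}wv_t$ satisfies $\partial_t\tilde v_t=(\Delta-\lambda)\tilde v_t+\tilde\Gamma_t\tilde v_t$, where
\[
\tilde\Gamma_tv=w\,\Gamma_t(w^{-1}v)-2\nabla\log w\cdot\nabla v+\big(w\Delta(w^{-1})-m^2\big)v .
\]
The coefficients of the last two terms are bounded and Lipschitz, uniformly in $\ell$. By \eqref{gag} and duality, multiplication by such functions is uniformly bounded for the norm $\|\cdot\|_{-s}$. Since $s\ge1/2$, we also have $\|\nabla v\|_{-s}+\|v\|_{-s}\le C\lambda^{1/2-s}\|v\|_s$. Thus
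\[
\|\tilde\Gamma_tv\|_{-s}\le(\delta_0+C\lambda^{-1/2})\lambda^{1-s}\|v\|_s .
\]
For $r\le r'$, the spectral theorem gives
\[
\|e^{t(\Delta-\lambda)}v\|_{r'}\le Ct^{-(r'-r)/2}e^{-\lambda t/2}\|v\|_r .
\]
We deduce that
\[
\|\tilde v_t\|_s\le Ct^{-\theta}\|\tilde v_0\|_{-\sigma}+C(\delta_0+\lambda^{-1/2})\lambda^{1-s}\int_0^t(t-\tau)^{-s}e^{-\lambda(t-\tau)/2}\|\tilde v_\tau\|_s\,d\tau .
\]
Splitting the integral at $t/2$, and using $s<1$ and $\theta<1$, we find
\[
\int_0^t(t-\tau)^{-s}e^{-\lambda(t-\tau)/2}\tau^{-\theta}d\tau\le C\lambda^{s-1}t^{-\theta}.
\]
For any $T>0$, the finite quantity $S=\sup_{0<t\le T}t^\theta\|\tilde v_t\|_s$ therefore satisfies
\[
S\le C\|\tilde v_0\|_{-\sigma}+C(\delta_0+\lambda^{-1/2})S,
\]
with $C$ independent of $T$. It remains to choose $\delta_0$ and $\lambda_0$ such that $C(\delta_0+\lambda_0^{-1/2})\le1/2$. \qed

\end{document}
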